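\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\db}{\bar\partial}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\reach}{reach}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\av}{av}

\begin{document}

\title{Subscalar operators without invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47A15, 47B40, 47A20, 47A60}
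\keywords{invariant subspaces, subscalar operators, generalized scalar extensions, growth conditions}

\begin{abstract}
We construct a Hilbert space operator which has a generalized scalar extension of order two and no non-trivial closed invariant subspace. This solves the invariant subspace problem for subscalar operators in the negative. We also find the critical smoothness. A Hilbert space operator having an extension with a $C^s$ functional calculus has a non-trivial invariant subspace if $s<1$, and need not have one if $s>1$. Applications to quotients of generalized scalar operators and to growth conditions for the resolvent are given.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preamble.}
One of the main reasons for extending an operator to a better one is the search for invariant subspaces. S.~Brown \cite{brown1} proved that a Hilbert space operator with a normal extension has a non-trivial invariant subspace; a short proof is due to J.E.~Thomson \cite{thomson}. M.~Putinar \cite{putinar} showed that hyponormal operators are subscalar of order two, that is, similar to restrictions of operators with a $C^2$ functional calculus. Brown \cite{brown2} used this to obtain invariant subspaces for hyponormal operators with thick spectrum. Here a compact set is thick if it is dominating in some non-empty open set, as is the case when it has interior points. J.~Eschmeier and B.~Prunaru \cite{eschmeier/prunaru} extended Brown's theorem to all restrictions and quotients of decomposable operators, and so to all subscalar operators, again assuming that the spectrum is thick. We refer to \cite{achp,eschmeier/putinar,laursen/neumann} for this theory.

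\subsection{Motivation.}
These results leave the following question. \emph{Does every subscalar operator have a non-trivial invariant subspace, whatever its spectrum?}

The answer is positive when the calculus of the extension lives on the unit circle. C.~Badea and V.~M\"uller \cite{badea/muller} characterized these operators by the growth condition
$$C^{-1}n^{-s}\|x\|\le\|T^nx\|\le Cn^s\|x\|\qquad(n\ge1).$$
Such an operator either has proper closed range or is itself generalized scalar. For decomposable operators the answer is negative, because quasinilpotent operators are decomposable. Quasinilpotent operators without invariant subspaces were constructed on $\ell^1$ by C.J.~Read \cite{read}, and on Hilbert space by Badea \cite{badea}, following the recent solution of the invariant subspace problem in \cite{claude}. These examples are not subscalar, since a quasinilpotent subscalar operator is nilpotent. We know of no earlier answer for subscalar operators, even on Banach spaces. Recent positive results for related classes can be found in \cite{gjwz,muller/tomilov}.

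We show that the answer is negative, already on Hilbert space and for the order two which occurs in Putinar's theorem. The extension can even have a $C^{1,\omega}$ calculus, for any prescribed modulus of continuity $\omega$ (Theorem~\ref{main}). In the other direction, Brown's theorem on subnormal operators remains true for Hilbert space operators having an extension with a $C^s$ calculus, $s<1$ (Theorem~\ref{holder}). Thus the critical smoothness is one derivative. The case $s=1$ itself is not decided here.

\subsection{Organization of the paper.}
In Section 2 we introduce finite-dimensional modules over $C^\infty(\C)$, called blocks, and approximate embeddings between them, called links.

Section 3 gives three ways of enlarging a block. The first is a variant of the coupling step of \cite{claude}; see also \cite{badea,tao}. The other two are the new ingredients. One joins distant points of the spectrum by a discrete Cauchy--Riemann equation, and the other turns nilpotent operators into polynomials in the operator under construction. None of them increases the norm of the calculus by more than a prescribed amount. The counterexample is obtained in Section 4, where we use the averaging argument of \cite{claude}.

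Section 5 contains the positive result and is independent of Sections 2--4. It uses the Cauchy transform, as in \cite{thomson}, and successive corrections in the spirit of \cite{brown1}. Some consequences are collected in the last section.

\subsection{Notation and terminology.}
All spaces are complex, operators are bounded, and invariant subspaces are closed. An operator on a space of dimension greater than one is \emph{transitive} if it has no non-trivial invariant subspace. We write $P_M$ for the orthogonal projection onto $M$ and $\av$ for the arithmetic mean over a finite set. The open unit disc is $\D$, and a \emph{domain} is a connected open set.

{\bf Subscalar operators.} Let $s\ge0$ and let $Y$ be a Banach space. An operator $S\in B(Y)$ is \emph{$C^s$-scalar} if there are a closed disc $\Delta$, a constant $C$ and a unital homomorphism $\Phi:C^\infty(\C)\to B(Y)$ such that
$$\Phi(z)=S,\qquad \|\Phi(f)\|\le C\|f\|_{C^s(\Delta)} .$$
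For non-integer $s$ this is the usual H\"older norm. The generalized scalar operators of \cite{colojoara/foias} are those which are $C^s$-scalar for some $s$. An operator is \emph{$C^s$-subscalar} if it is similar to the restriction of a $C^s$-scalar operator to an invariant subspace. For integer $s$ one also says \emph{subscalar of order $s$}.

{\bf Moduli of continuity.} In Sections 2--4 we fix a non-decreasing function $\omega:(0,\infty)\to(0,\infty)$ with $\omega(0+)=0$. For $f\in C^\infty(\C)$ set
$$[f]=\sup_{\D}|\nabla f|+\sup_{z,w\in\D,\ z\ne w}\frac{|\nabla f(z)-\nabla f(w)|}{\omega(|z-w|)} .$$
Replacing $\omega(r)$ by $\omega(r)+r$ only decreases $[f]$, so we may and do assume that $\omega(r)\ge r$.

\section{Blocks and links}

Let $F\subset\D$ be finite and non-empty, and let $d\ge1$. Denote by $K(F,d)$ the algebra of all functions from $F$ to $R_d=\C[t]/(t^d)$. We adjoin a commuting element $\nu$ with $\nu^2=0$ and set
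$$L(F,d)=K(F,d)\oplus\nu K(F,d).$$
Each element of this algebra is uniquely written as $v=\sum_{i<d}\sum_{k\le1}v_{ik}t^i\nu^k$, with \emph{coefficients} $v_{ik}\in\C^F$.

\begin{dfn}
A \emph{block} is an algebra $L=L(F,d)$ endowed with a Hilbert space norm. We write $K=K(F,d)$, and denote by $\|a\|_\op$ the norm of the operator of multiplication by $a\in L$ on $L$. Set $\BB(L)=\{a\in tK:\|a\|_\op\le1\}$ and
$$\reach_L(v,w)=\max\{|\langle av,w\rangle|:a\in\BB(L)\}\qquad(v,w\in K).$$
The block \emph{lies over} a set $U$ if $F\subset U$.
\end{dfn}

The term reach is borrowed from \cite{tao}. The set $\BB(L)$ is compact, and $\reach_L$ is a continuous function bounded by $\|v\|\|w\|$. For $f\in C^\infty(\C)$ put
$$f_L=f|_F+\nu\,(\db f)|_F\in L .$$
The map $f\mapsto f_L$ is a unital homomorphism. If $p$ is a polynomial in $z$, then $p_L=p|_F\in K$. In particular $K$ is invariant under multiplication by $z_L$, which we denote simply by $z$. It is not invariant under multiplication by a general $f_L$.

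For $0<\eta<1$ we shall use the auxiliary norm
$$\|v\|_\eta^2=\sum_{i,k}\eta^{2(1+i+k)}\sum_{\ld\in F}|v_{ik}(\ld)|^2\qquad(v\in L).$$
It satisfies
\begin{equation}\label{flat}
\|tv\|_\eta\le\eta\|v\|_\eta,\qquad \|f_Lv\|_\eta\le\Bigl(\max_F|f|+\eta[f]\Bigr)\|v\|_\eta .
\end{equation}

\begin{dfn}
Let $L,L'$ be blocks lying over a domain $U\subset\D$, with corresponding subspaces $K,K'$. A \emph{$\gamma$-link over $U$} from $L$ to $L'$ consists of a linear isometry $J:K\to K'$ and linear maps $W_i:K'\to K$ $(1\le i\le k)$, where $k=1$ or $2$, such that:
\begin{itemize}
\item[(L1)] $\av_i\|W_iv\|^2\le\|v\|^2$ for $v\in K'$, and $\|W_iJ-I\|\le\gamma$ for each $i$;
\item[(L2)] $\|zJv-J(zv)\|\le\gamma\|v\|$ for $v\in K$;
\item[(L3)] $\|f_{L'}\|_\op\le\max\{\|f_L\|_\op,\sup_U|f|\}+\gamma[f]$ for $f\in C^\infty(\C)$;
\item[(L4)] $\reach_{L'}(v,w)\ge\av_i\reach_L(W_iv,W_iw)-\gamma\|v\|\|w\|$ for $v,w\in K'$.
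\end{itemize}
\end{dfn}

All our links arise in the same way. The maps $W_i$ are restrictions of linear maps $W_i:L'\to L$, and the norm of $L'$ is defined by
\begin{equation}\label{norm}
\|v\|^2=\av_i\|W_iv\|^2+|v|_0^2,
\end{equation}
where $|\cdot|_0$ is a hilbertian seminorm. In this situation we say that $a'\in L'$ is \emph{$\beta$-close} to $(a_1,\dots,a_k)\in L^k$ if
$$\av_i\|W_i(a'v)-a_iW_iv\|^2+|a'v|_0^2\le\beta^2\|v\|^2\qquad(v\in L').$$
By the triangle and Cauchy--Schwarz inequalities, this implies
\begin{equation}\label{close}
\begin{gathered}
\|a'\|_\op\le\max_i\|a_i\|_\op+\beta,\\
\bigl|\langle a'v,w\rangle-\av_i\langle a_iW_iv,W_iw\rangle\bigr|\le\beta\|v\|\|w\|.
\end{gathered}
\end{equation}

Until the end of Section 3, the letter $C$ and the symbol $O(\cdot)$ refer to constants which depend only on $\omega$ and on the given block $L$.

\begin{lem}\label{criterion}
Let $L,L'$ lie over $U$, let the norm of $L'$ be given by \eqref{norm}, and let $0<\beta\le\frac12$. Suppose that:

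{\rm(a)} there is a linear map $J_0:K\to K'$ such that, for all $i$ and $v\in K$,
$$\|W_iJ_0v-v\|+|J_0v|_0+\|zJ_0v-J_0(zv)\|\le\beta\|v\|;$$

{\rm(b)} {\rm(L3)} holds with $\gamma=\beta$;

{\rm(c)} for all $a_1,\dots,a_k\in\BB(L)$ some $a'\in tK'$ is $\beta$-close to $(a_1,\dots,a_k)$.

\noindent Then $J=J_0(J_0^*J_0)^{-1/2}$ and the maps $W_i$ form an $O(\beta)$-link over $U$.
\end{lem}

\begin{proof}
By (a), the singular values of $J_0$ lie in $[1-\beta,1+\beta]$. Hence $J$ is an isometry and $\|J-J_0\|\le\beta$. We have $\|W_i\|\le\sqrt2$, and $\|z_{L'}\|_\op\le C$ by (b). This gives (L1) and (L2).

Given $v,w\in K'$, choose $a_i\in\BB(L)$ with $\langle a_iW_iv,W_iw\rangle=\reach_L(W_iv,W_iw)$. By (c) and \eqref{close},
$$(1+\beta)\reach_{L'}(v,w)\ge\av_i\reach_L(W_iv,W_iw)-\beta\|v\|\|w\| .$$
Thus (L4) holds with $\gamma=2\beta$.
\end{proof}

\section{Three extensions of a block}

Throughout this section $L=L(F,d)$ is a block lying over a domain $U\subset\D$, and $\gamma>0$. Each proof depends on a small parameter $\eta$ and verifies the hypotheses of Lemma~\ref{criterion} with $\beta=O(\eta)$. All other parameters are chosen after $\eta$.

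The first extension places all vectors of $K$ at angle $\pi/4$ with an ideal of $K'$. The operators $y$ and $t'$ in its proof are modelled on those of \cite{claude}; compare \cite[Lemma 2.4 and Section 3]{badea}.

\begin{lem}[Coupling]\label{coupling}
Let $r=d^2$. There is a $\gamma$-link over $U$ from $L$ to a block $L'=L(F,2r)$ such that $M=t^rK'$ satisfies
$$\|P_MJv\|=\|(I-P_M)Jv\|=\|v\|/\sqrt2\qquad(v\in K).$$
\end{lem}

\begin{proof}
Let $D=2d$. For $v=(v_0,\dots,v_{D-1})\in L^D$ set
$$W_1v=v_0,\qquad W_2v=v_{D-1},\qquad |v|_0^2=\sum_{0<j<D-1}\|v_j\|_\eta^2,$$
and give $L^D$ the norm \eqref{norm}. List the $D$-th roots of unity as $\theta_0,\dots,\theta_{D-1}$, with $\theta_0=-1$ and $\theta_{D-1}=1$. For $\tau>0$ define commuting operators on $L^D$ by
$$(xv)_j=tv_j,\qquad (yv)_j=\theta_jtv_j+\tau v_{j-1}\qquad(v_{-1}=0).$$
The characteristic polynomial of $y$, as a matrix over $R_d$, is
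$$\prod_j(X-\theta_jt)=X^D-t^D=X^D .$$
Hence $y^D=0$.

Let $\mathbf e=(1,0,\dots,0)$. The vector $y^j\mathbf e$ has entry $\tau^j$ at the place $j$ and zeros after it. Therefore the vectors $x^iy^j\mathbf e$ $(i<d,\ j<D)$ form a basis of $L^D$ over the ring $A=\C^F\oplus\nu\C^F$, and a basis of $K^D$ over $\C^F$. Let $Q$ be the $A$-linear map which sends $x^{d-1}y^j\mathbf e$ to $y^{j+1}\mathbf e$ for each $j$ and annihilates the other basis vectors. For $c>0$ put $t'=x+cQ$. Then
$$(t')^{i+dj}\mathbf e=c^jx^iy^j\mathbf e,\qquad (t')^d=cy,\qquad (t')^{2r}=0 .$$
We identify $L'=L(F,2r)$ with $L^D$ by $\sum a_nt^n\mapsto\sum a_n(t')^n\mathbf e$, where $a_n\in A$. Then $K'=K^D$, the variable $t$ of $L'$ acts as $t'$, and $A$ acts coordinatewise.

Set $Jv=(v,0,\dots,0,v)$. This is an isometry which satisfies condition (a) with $\beta=0$. Condition (b) follows from \eqref{flat}. To check (c), let $T_1$ (resp.\ $T_2$) multiply the first (resp.\ last) coordinate by $t$ and annihilate the others. If $\tau$ and then $c$ are small enough, \eqref{flat} gives
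$$\|y-(T_2-T_1)\|\le2\eta,\qquad \|t'-(T_1+T_2)\|\le2\eta .$$
Thus $b_1=(t'-y)/2$ and $b_2=(t'+y)/2$ are multiplications by elements of $tK'$, and $\|b_i-T_i\|\le2\eta$. Let $a_i=\sum_{n=1}^{d-1}a_{in}t^n\in\BB(L)$ for $i=1,2$. Then $\sum_{i,n}a_{in}b_i^n$ differs by $O(\eta)$ from the operator
$$v\mapsto(a_1v_0,0,\dots,0,a_2v_{D-1}),$$
so it is $O(\eta)$-close to $(a_1,a_2)$.

Finally, $M$ is both the range and the kernel of $(t')^r=c^dy^d$ on $K'$. Since $(y^du)_0=(-t)^du_0=0$ for every $u\in K'$, the vector $(v,0,\dots,0)$ is orthogonal to $M$. The vector $(0,\dots,0,v)$ is annihilated by $y^d$, so it belongs to $M$. Both have norm $\|v\|/\sqrt2$, and their sum is $Jv$.
\end{proof}

Vectors with disjoint supports in $F$ have reach zero. The second extension removes this obstacle. The coefficients of low degree are forced to be almost holomorphic, so that they cannot be localized, while those of high degree remain free.

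\begin{lem}[Gluing]\label{gluing}
Let $1\le r<d$ and $M=t^rK$. There is a $\gamma$-link over $U$ from $L$ to a block $L'$, with a single map $W$, such that $\reach_{L'}(v,w)>0$ whenever $v,w\in K'$ satisfy
$$\|v\|,\|w\|\le2,\qquad \|(I-P_M)Wv\|\ge\tfrac12,\qquad \|P_MWw\|\ge\tfrac12 .$$
\end{lem}

\begin{proof}
Choose $\rho>0$ such that $\omega(\rho)\le\eta^{d+2}$ and the closed discs $\Delta_\ld$ with radius $\rho$ and centres $\ld\in F$ are disjoint and contained in $U$. For $0<\delta<\rho$ set
$$F'=U\cap\delta(\Z+i\Z),\qquad G_\ld=F'\cap\Delta_\ld,\qquad L'=L(F',d),$$
and define $W:L'\to L$ by
$$(Wv)(\ld)=\av_{\mu\in G_\ld}v(\mu).$$

{\bf The norm.} Let $m$ be the sum of $\delta^2$ times the counting measure of $F'$ and the uniform probability measures of the sets $G_\ld$. Then $m(F')\le9+|F|$. Write $\|\cdot\|_m$ for the norm of $L^2(m)$. On the set
$$F^\circ=\{\mu\in F':\mu+\delta,\ \mu+i\delta\in F'\}$$
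define
$$D_1g=\frac{g(\cdot+\delta)-g}{\delta},\qquad D_2g=\frac{g(\cdot+i\delta)-g}{\delta},\qquad \bar D=\frac{D_1+iD_2}{2},$$
and put $\|g\|_\circ^2=\delta^2\sum_{F^\circ}|g|^2$. For $u=g+\nu h$, where $g,h\in\C^{F'}$, set
\begin{align*}
N_0(u)^2&=\|g\|_m^2+\eta^2\|h\|_m^2,\\
N_1(u)^2&=N_0(u)^2+\eta^2\|D_1g\|_\circ^2+\eta^2\|D_2g\|_\circ^2+\frac{\eta^4}{\omega(\delta)^2}\|\bar Dg-h\|_\circ^2 .
\end{align*}
For $v=\sum_{j<d}u_jt^j\in L'$, where $u_j\in\C^{F'}\oplus\nu\C^{F'}$, let
$$|v|_0^2=\sum_{j<r}\eta^{2(j+1)}N_1(u_j)^2+\sum_{j\ge r}\eta^{2(j+1)}N_0(u_j)^2 .$$
We give $L'$ the norm \eqref{norm}. Since $N_0\le N_1$, we have
\begin{equation}\label{tsmall}
|tv|_0\le\eta|v|_0,\qquad W(tv)=tWv,\qquad |1|_0=O(\eta),\qquad W1=1 .
\end{equation}

{\bf The calculus.} Multiplication by $f_{L'}$ sends $(g,h)$ to $(fg,\,fh+g\db f)$. We have
$$D_1(fg)=fD_1g+g(\cdot+\delta)D_1f,$$
a similar identity for $D_2$, and
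\begin{align*}
\bar D(fg)-(fh+g\db f)={}&f(\bar Dg-h)+(\bar Df-\db f)g\\
&+\frac\delta2\,(D_1f\,D_1g+iD_2f\,D_2g).
\end{align*}
Moreover $|D_1f|,|D_2f|\le[f]$, $|\bar Df-\db f|\le\omega(\delta)[f]$ and $\delta\le\omega(\delta)$. So each weighted function occurring in $N_l(u)$, $l=0,1$, is multiplied by $f$, up to an error of norm $O(\eta)[f]N_l(u)$. Consequently
\begin{equation}\label{calc}
|f_{L'}v|_0\le\Bigl(\sup_U|f|+O(\eta)[f]\Bigr)|v|_0 .
\end{equation}
On $G_\ld$ the functions $f$ and $\db f$ differ from their values at $\ld$ by at most $\omega(\rho)[f]$. Each coefficient of $v$ has $L^2(m)$-norm at most $\eta^{-d-1}|v|_0$. By the choice of $\rho$,
\begin{equation}\label{mean}
\|W(f_{L'}v)-f_LWv\|=O(\eta)[f]\,|v|_0 .
\end{equation}
These two estimates give condition (b).

{\bf The link.} For $a=\sum a_jt^j\in K$ let $q_j$ be the Lagrange polynomial which interpolates $a_j$ on $F$, and put $J_0a=\sum(q_j)_{L'}t^j\in K'$. Since $\sup_\D|q_j|+[q_j]\le C\|a\|$, formulas \eqref{tsmall}--\eqref{mean} give
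$$\|W((J_0a)v)-aWv\|=O(\eta)\|a\|\,|v|_0,\qquad |(J_0a)v|_0\le C\|a\|\,|v|_0 .$$
If $a\in tK$, then $J_0a\in tK'$ and the last constant $C$ can be replaced by $O(\eta)$. This proves (c). Taking $v=1$ we get, for every $a\in K$,
$$\|WJ_0a-a\|+|J_0a|_0=O(\eta)\|a\| .$$
Apply this to $a$ and to $za$, and use \eqref{calc} and \eqref{mean} with $f=z$. We obtain $\|zJ_0a-J_0(za)\|=O(\eta)\|a\|$, which proves (a). All these estimates are uniform in $\delta$.

\medskip
For $v\in K'$ and $\ld\in F$ let $S_\ld(v)=\{\mu\in G_\ld:v(\mu)\notin t^rR_d\}$.

\medskip
\noindent{\bf Claim.} Fix $\eta$ and $\rho$. If $\delta$ is small enough, then $|S_\ld(v)|\ge|G_\ld|/2$ for all $\ld\in F$ and all $v\in K'$ with $\|v\|\le2$ and $\|(I-P_M)Wv\|\ge\frac12$.

\smallskip
\noindent{\bf Proof.} Suppose that this fails for a sequence $\delta_n\to0$, vectors $v_n$ and a fixed $\ld$. For $j<r$ let $g_{n,j}$ be the coefficient of $t^j$ in $v_n$. We regard it as a step function on $\C$, equal to $g_{n,j}(\mu)$ on the square $\mu+[0,\delta_n)^2$ for $\mu\in F'$, and to zero elsewhere.

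The numbers $N_1(g_{n,j})$ are bounded. Hence the functions $g_{n,j}$ are bounded in $L^2$, and so are their difference quotients $D_1g_{n,j}$ and $D_2g_{n,j}$ on each compact subset of $U$, for large $n$. Summing differences along lattice paths, we find for each compact $E\subset U$ a constant $B$ such that
$$\|g_{n,j}(\cdot+\xi)-g_{n,j}\|_{L^2(E)}\le B(|\xi|+\delta_n)$$
for small $\xi$ and large $n$. By the Kolmogorov--Riesz theorem we may assume that $g_{n,j}\to g_j$ in $L^2_{\rm loc}(U)$ for all $j<r$.

Since $v_n\in K'$, it has no term in $\nu$. The last term of $N_1$ therefore gives $\|\bar Dg_{n,j}\|_\circ\to0$. Summation by parts shows that $\db g_j=0$ in the sense of distributions, so $g_j$ is holomorphic on $U$.

If all $g_j$ were zero, then the coefficients of $Wv_n$ of degree less than $r$ would tend to zero, contrary to $\dist(Wv_n,M)\ge\frac12$. So some $g_j$ is not identically zero. As $U$ is connected, $g_j\ne0$ almost everywhere. By convergence in measure, the area of the zero set of $g_{n,j}$ in a fixed compact neighbourhood of $\Delta_\ld$ tends to zero. But this zero set contains the squares attached to at least half of the points of $G_\ld$, and $\delta_n^2|G_\ld|\to\pi\rho^2$. This contradiction proves the claim.

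\medskip
{\bf The reach.} Take $\delta$ as in the claim and $v,w$ as in the lemma. Choose a unit vector $u\in M$ with $|\langle u,Ww\rangle|\ge\frac12$. Define $u'\in t^rK'$ by
$$u'(\mu)=\frac{|G_\ld|}{|S_\ld(v)|}\,u(\ld)\qquad(\mu\in S_\ld(v),\ \ld\in F),$$
and $u'=0$ elsewhere. Then $Wu'=u$. The coefficients of $u'$ are bounded by $C$, and only $N_0$ enters into $|u'|_0$. Thus $|u'|_0=O(\eta)$, and
$$|\langle u',w\rangle|\ge\tfrac12-O(\eta)>0$$
if $\eta$ was chosen small enough. At each point of $S_\ld(v)$ the value of $v$ is $t^j$ times a unit of $R_d$, with $j<r$. Dividing pointwise, we obtain $u'=av$ for some $a\in tK'$. Hence $\reach_{L'}(v,w)>0$.
\end{proof}

The reach is defined by nilpotent elements, whereas polynomials in $z$ give only scalar functions on $F$. The third extension passes from the former to the latter.

\begin{lem}[Conversion]\label{conversion}
Let $d\ge2$. There are a $\gamma$-link over $U$ from $L$ to a block $L'=L(F',d)$, a polygonal tree $\Gamma$ with $F'\subset\Gamma\subset U$, and a finite set $\PP$ of polynomials such that
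$$\max_\Gamma|p|<2,\qquad \|p_{L'}\|_\op<2\qquad(p\in\PP)$$
and, for all $v,w$ in the unit ball of $K$,
$$\reach_L(v,w)\le\max_{p\in\PP}|\langle p_{L'}Jv,Jw\rangle|+\gamma .$$
\end{lem}

\begin{proof}
For small $\rho>0$ the points $\ld+\rho\theta$, where $\ld\in F$ and $\theta^d=1$, are distinct and form a set $F'\subset U$. Regard $L$ as the subalgebra of $L'=L(F',d)$ consisting of the functions which do not depend on $\theta$. Define $X\in\C^{F'}$ by $X(\ld+\rho\theta)=\eta^3\theta$. Then $X^d=\eta^{3d}$, and each $v\in L'$ is uniquely written as $v=\sum_{j<d}v_jX^j$ with $v_j\in L$. Set
$$Wv=\sum_{j<d}v_jt^j,\qquad |v|_0^2=\sum_{j<d}\eta^{2j}\|v_j\|_\eta^2,$$
and give $L'$ the norm \eqref{norm}. In the coordinates $(\ld,\theta)$ this norm does not depend on $\rho$.

The map $W$ is $L$-linear, and
$$|tv|_0\le\eta|v|_0,\qquad |Xv|_0\le\eta|v|_0,\qquad W(Xv)-tWv=\eta^{3d}v_{d-1}.$$
Since $\|v_{d-1}\|\le C\eta^{-2d}|v|_0$, the last vector has norm $O(\eta)|v|_0$. It follows that, for $a=\sum_{n=1}^{d-1}a_nt^n\in\BB(L)$, both the element $a\in tK'$ and the scalar function
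$$\varphi_a=\sum_{n=1}^{d-1}a_nX^n\in\C^{F'}$$
are $O(\eta)$-close to $a$. In particular (c) holds.

The coefficients of $f_{L'}-f_L$ are bounded by $\omega(\rho)[f]$. Hence, for small $\rho$, multiplication by $f_{L'}-f_L$ on $L'$ has norm at most $\eta[f]$ for all $f$. Together with \eqref{flat} this gives (b). The inclusion $J_0:K\to K'$ satisfies $WJ_0=I$ and $|J_0v|_0=O(\eta)\|v\|$, and the preceding estimate for $f=z$ gives the rest of (a).

By \eqref{close} and (L1),
$$\|\varphi_a\|_\op\le1+O(\eta),\qquad |\langle\varphi_aJv,Jw\rangle-\langle av,w\rangle|=O(\eta)\|v\|\|w\| .$$
Thus $\max_{F'}|\varphi_a|\le\|\varphi_a\|_\op<2$ for small $\eta$. Since $U$ is a domain, it contains a polygonal tree $\Gamma\supset F'$. Extend $\varphi_a$ to a continuous function of modulus less than $2$ on $\Gamma$. As $\Gamma$ has empty interior and connected complement, this function is a uniform limit of polynomials, by Mergelyan's theorem. After a small correction by a Lagrange polynomial we obtain a polynomial $p_a$ with $p_a|_{F'}=\varphi_a$ and $\max_\Gamma|p_a|<2$. Let $\PP$ consist of the polynomials $p_a$, where $a$ runs through a finite $\eta$-net of $\BB(L)$ for the norm $\|\cdot\|_\op$.
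\end{proof}

\section{A transitive subscalar operator}

We can now prove the main result.

\begin{thm}\label{main}
Let $\omega$ be a modulus of continuity and let $\e>0$. There exist separable infinite-dimensional Hilbert spaces $H\subset Y$ and a unital homomorphism $\Phi:C^\infty(\C)\to B(Y)$ such that:

{\rm(1)} $\|\Phi(f)\|\le\sup_\D|f|+\e[f]$ for every $f\in C^\infty(\C)$;

{\rm(2)} $H$ is invariant under $S=\Phi(z)$, and $T=S|_H$ has no non-trivial closed invariant subspace;

{\rm(3)} $\sigma(T)\subset\sigma(S)$, and $\sigma(S)$ has Hausdorff dimension at most one.

\noindent In particular, $T$ is a transitive subscalar operator of order two.
\end{thm}

\begin{proof}
{\bf The blocks.} We construct blocks $L_n\supset K_n$ lying over domains $U_n$, where $\D=U_0\supset U_1\supset\cdots$, and positive numbers $\e_0\ge\e_1\ge\cdots$. Let $\e_0=\min\{\e/2,1/40\}$, and let $L_0=L(\{0\},1)$ with the norm $\|\cdot\|_{\e_0}$.

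At step $n\ge1$ we put $\gamma_n=2^{-n}\e_{n-1}$ and choose a $\gamma_n$-link $(J_n,W_{n,i})$ over $U_{n-1}$ from $L_{n-1}$ to a new block $L_n$. Thus
\begin{equation}\label{tail}
\sum_{k>n}\gamma_k\le\e_n\qquad(n\ge0).
\end{equation}
We identify $K_{n-1}$ with a subspace of $K_n$ by means of $J_n$, and write $\reach_n$ for $\reach_{L_n}$. The three extensions are used in turn.

If $n\equiv1\pmod3$, we use Lemma~\ref{coupling} and set $U_n=U_{n-1}$, $\e_n=\e_{n-1}$.

If $n\equiv2\pmod3$, we use Lemma~\ref{gluing}, with the ideal $M$ obtained at the previous step, and set $U_n=U_{n-1}$. Let $\Sigma_n$ be the set of vectors of $K_n$ at distance at most $\frac18$ from the unit sphere of $K_{n-2}$. If $v\in\Sigma_n$, then by (L1) the vector $W_{n,1}v$ is at distance at most $\frac18+\frac1{40}$ from this sphere. By Lemma~\ref{coupling}, its projections onto $M$ and $M^\perp$ both have norm at least $\frac1{\sqrt2}-\frac18-\frac1{40}>\frac12$. Lemma~\ref{gluing} and compactness give
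$$\kappa_n:=\min_{v,w\in\Sigma_n}\reach_n(v,w)>0 .$$
Set $\e_n=\min\{\e_{n-1},\kappa_n/4\}$.

If $n\equiv0\pmod3$, we use Lemma~\ref{conversion} and obtain $\Gamma_n$ and $\PP_n$. Let $U_n$ be the open $r$-neighbourhood of $\Gamma_n$, with $r$ so small that $U_n\subset U_{n-1}$ and $\sup_{U_n}|p|<2$ for $p\in\PP_n$. Since $\Gamma_n$ has finite length, we can also require that $\overline{U_n}$ be covered by discs whose radii $r_j$ satisfy
\begin{equation}\label{cover}
\sum_jr_j^{1+1/n}\le1/n .
\end{equation}
Then choose $\e_n\le\e_{n-1}$ such that
\begin{equation}\label{polys}
\e_n[p]\le1,\qquad \e_n\sum_jj2^{j-1}|p_j|\le1/n\qquad\Bigl(p=\sum_jp_jz^j\in\PP_n\Bigr).
\end{equation}
This completes the construction. By \eqref{flat}, (L3) and \eqref{tail},
\begin{equation}\label{uniform}
\|f_{L_n}\|_\op\le\sup_\D|f|+2\e_0[f]\qquad(n\ge0).
\end{equation}

{\bf The operator $T$.} Let $H$ be the completion of $\bigcup_nK_n$. It is separable, and it is infinite-dimensional because each coupling increases the dimension. Let $Z_n$ be multiplication by $z$ on $K_n$. By \eqref{uniform}, $\|Z_n\|\le2$. By (L2) and \eqref{tail}, the limit $Tv=\lim_kZ_kv$ exists for $v\in\bigcup_nK_n$. It defines $T\in B(H)$ with $\|T\|\le2$ and $\|Tv-Z_nv\|\le\e_n\|v\|$ for $v\in K_n$. Telescoping gives
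\begin{equation}\label{powers}
\|T^jv-Z_n^jv\|\le j2^{j-1}\e_n\|v\|\qquad(v\in K_n).
\end{equation}
The operators $Z_kP_{K_k}$ are uniformly bounded and converge strongly to $T$. Hence $\|p(T)\|\le\liminf_k\|p_{L_k}\|_\op$ for every polynomial $p$. By (L3), \eqref{tail} and \eqref{polys} we obtain
\begin{equation}\label{three}
\|p(T)\|\le2+\e_n[p]\le3\qquad(p\in\PP_n).
\end{equation}

{\bf Transitivity.} Suppose that $T$ has a non-trivial invariant subspace. Then there are unit vectors $\xi,\zeta\in H$ such that $\langle p(T)\xi,\zeta\rangle=0$ for all polynomials $p$. Put $\xi_N=P_{K_N}\xi$ and $\zeta_N=P_{K_N}\zeta$.

If $N+1$ is a multiple of $3$, then Lemma~\ref{conversion}, \eqref{polys}, \eqref{powers} and \eqref{three} give
\begin{align*}
\reach_N(\xi_N,\zeta_N)&\le\max_{p\in\PP_{N+1}}|\langle p(T)\xi_N,\zeta_N\rangle|+\frac1{N+1}+\gamma_{N+1}\\
&\le3\|\xi-\xi_N\|+3\|\zeta-\zeta_N\|+\frac1{N+1}+\gamma_{N+1}.
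\end{align*}
Therefore
\begin{equation}\label{zero}
\liminf_{N\to\infty}\reach_N(\xi_N,\zeta_N)=0 .
\end{equation}

We contradict this by the averaging argument of \cite{claude} (see \cite[Lemma 2.3]{badea}). Fix $n\equiv2\pmod3$ so large that there are unit vectors $a,b\in K_{n-2}$ with $\|\xi-a\|,\|\zeta-b\|\le\frac1{40}$. Let $N>n$. For each choice of indices $\alpha=(i_{n+1},\dots,i_N)$ set
$$W_\alpha=W_{n+1,i_{n+1}}\cdots W_{N,i_N}:K_N\to K_n .$$
By (L1), $\av_\alpha\|W_\alpha v\|^2\le\|v\|^2$, and the same holds for shorter products. Since
$$W_\alpha a-a=\sum_{k=n+1}^NW_{n+1,i_{n+1}}\cdots W_{k-1,i_{k-1}}(W_{k,i_k}a-a),$$
we get
$$\Bigl(\av_\alpha\|W_\alpha\xi_N-a\|^2\Bigr)^{1/2}\le\|\xi_N-a\|+\sum_{k>n}\gamma_k\le\frac1{20}.$$
By Chebyshev's inequality, $\|W_\alpha\xi_N-a\|>\frac18$ for less than a quarter of the choices $\alpha$. The same is true for $\zeta_N$ and $b$. So $W_\alpha\xi_N$ and $W_\alpha\zeta_N$ both belong to $\Sigma_n$ for at least half of the choices.

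Now iterate (L4). By (L1) and the Cauchy--Schwarz inequality, the mean error at step $k$ is at most $\gamma_k$. Hence
$$\reach_N(\xi_N,\zeta_N)\ge\av_\alpha\reach_n(W_\alpha\xi_N,W_\alpha\zeta_N)-\e_n\ge\frac{\kappa_n}2-\frac{\kappa_n}4 .$$
This holds for all $N>n$ and contradicts \eqref{zero}.

{\bf The extension.} Let $\widetilde Y$ be the ultraproduct of the Hilbert spaces $L_n$ along a free ultrafilter. By \eqref{uniform}, the formula $\Phi(f)(v_n)_n=(f_{L_n}v_n)_n$ defines a unital homomorphism satisfying (1). The map $x\mapsto(P_{K_n}x)_n$ embeds $H$ isometrically into $\widetilde Y$. Since $Z_nP_{K_n}x-P_{K_n}Tx\to0$, we have $\Phi(z)x=Tx$ for $x\in H$. Let $Y$ be the closed linear span of the vectors $\Phi(f)x$ with $x\in H$. It is separable, and we restrict $\Phi$ to it.

{\bf The spectrum.} Let $\ld\notin\overline{U_n}$, and choose $f\in C^\infty(\C)$ equal to $(z-\ld)^{-1}$ near $\overline{U_n}$. Then $(z-\ld)f_{L_k}=1$ for $k\ge n$, so $\Phi(f)$ is the inverse of $S-\ld$. Thus $\sigma(S)\subset\bigcap_n\overline{U_n}$, and this set has Hausdorff dimension at most one by \eqref{cover}. If $\ld\notin\sigma(S)$, then $T-\ld$ is bounded below. Its range is a non-zero invariant subspace, hence equals $H$. So $\ld\notin\sigma(T)$.
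\end{proof}

\begin{rmk}
The term $\nu\db f$ is what reconciles Lemma~\ref{gluing} with the calculus. On $K'$ the norm $N_1$ imposes the Cauchy--Riemann equation. On $L'$ it only asks that the coefficient of $\nu$ be the $\db$-derivative of the other coefficient, and this relation is preserved by every smooth function.
\end{rmk}

\section{Extensions with a H\"older calculus}

In this section we show that the derivative in Theorem~\ref{main} cannot be replaced by a H\"older condition.

\begin{thm}\label{holder}
Let $H$ be a Hilbert space of dimension greater than one and let $0\le s<1$. Then every $C^s$-subscalar operator $T\in B(H)$ has a non-trivial invariant subspace.
\end{thm}

The extension may act on any Banach space. We need two lemmas, in which $(\Omega,m)$ is a finite measure space, $1<q<\infty$, and $V:H\to L^q(m)$ is a compact operator satisfying the following condition:
\begin{itemize}
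\item[$(*)$] there is no set $G$ of positive measure such that $x\mapsto(Vx)|_G$ is a bounded operator from $H$ to $L^\infty(G)$.
\end{itemize}
For $f\in L^\infty(m)$ we denote by $V'f$ the functional $x\mapsto\int fVx\,dm$.

\begin{lem}\label{spike}
There is a constant $c_q$, depending only on $q$, with the following property. If $H_0\subset H$ is a closed subspace of finite codimension and $m(G)>0$, then there are $E\subset G$ with $m(E)>0$ and a non-zero $h\in H_0$ such that
$$|Vh-1|\le\tfrac18\ \text{ on }E,\qquad \int_E|Vg|\,dm\le c_q\,m(E)\frac{\|g\|}{\|h\|}\quad(g\in H).$$
\end{lem}

\begin{proof}
After shrinking $G$, there is $\kappa_0\ge1$ such that $|Vg|\le\kappa_0\|g\|$ on $G$ for all $g\in H_0^\perp$. The number
$$A=\sup\bigl\{\kappa^q\,m(G\cap\{|Vg|>\kappa\}):\kappa\ge\kappa_0,\ g\in H_0,\ \|g\|=1\bigr\}$$
is finite by Chebyshev's inequality and positive by $(*)$. Choose $\kappa$ and $g_0$ for which this expression exceeds $A/2$. The part of $G$ where $|Vg_0|>4\kappa$ has measure at most $A\kappa^{-q}/4$. Hence the part where $\kappa<|Vg_0|\le4\kappa$ has measure at least $A\kappa^{-q}/4$.

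The annulus $\{\kappa\le|w|\le4\kappa\}$ is covered by $N$ discs of radius $\kappa/8$ centred in it, where $N$ is an absolute constant. So there are $c$ with $|c|\ge\kappa$ and $E\subset G$ with $m(E)\ge A\kappa^{-q}/(4N)$ such that $|Vg_0-c|\le\kappa/8$ on $E$. Put $h=g_0/c$; then $\kappa\le1/\|h\|$. For a unit vector $g\in H_0$,
$$\int_E|Vg|\,dm\le\kappa\,m(E)+\int_\kappa^\infty Au^{-q}\,du\le\Bigl(1+\frac{4N}{q-1}\Bigr)\kappa\,m(E).$$
For a unit vector $g\in H_0^\perp$ the integral is at most $\kappa\,m(E)$.
\end{proof}

\begin{lem}\label{step}
Let $x\in H$, $f\in L^\infty(m)$ and $e=\|fVx\|_1$. Then there are $x'\in H$ and $f'\in L^\infty(m)$ such that
$$\|f'Vx'\|_1\le\tfrac34e,\qquad \|x'-x\|\le4\sqrt e,\qquad \|V'f'-V'f\|\le9c_q\sqrt e .$$
\end{lem}

\begin{proof}
We may assume that $e>0$. By compactness there is a closed subspace $H_0$ of finite codimension such that
\begin{equation}\label{small}
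\|fVg\|_1\le\frac{\sqrt e}{16}\|g\|\qquad(g\in H_0).
\end{equation}

{\bf The sets $E_j$.} Every subset of $\{fVx\ne0\}$ of positive measure contains a set $G$ of positive measure on which $\sup|f|\le2\inf|f|$ and $|Vx-c|\le|c|/16$ for some $c\ne0$. Apply Lemma~\ref{spike} to $G$ and multiply the resulting vector by $c$. By exhaustion we obtain finitely many disjoint sets $E_j$ and vectors $h_j\in H_0$ such that the positive numbers $e_j=\int_{E_j}|fVx|\,dm$ satisfy $\sum e_j\ge\frac{15}{16}e$, and
\begin{equation}\label{pieces}
|Vx-Vh_j|\le\tfrac15|Vx|\ \text{ on }E_j,\qquad \|V'(f1_{E_j})\|\le3c_q\frac{e_j}{\|h_j\|}.
\end{equation}

We discard the indices with $\|h_j\|^2<2e_j$. To estimate the sum $B$ of the corresponding numbers $e_j$, let $g=\sum\pm h_j$ over these indices, with independent random signs. Then $\E\|g\|\le\sqrt{2B}$, and by Jensen's inequality $\E|Vg|\ge|Vh_j|\ge\frac45|Vx|$ on each discarded $E_j$. By \eqref{small}, $\frac45B\le\sqrt{2eB}/16$, so $B\le e/16$. Thus the complement $\Omega_0$ of the union of the remaining sets satisfies
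$$\int_{\Omega_0}|fVx|\,dm\le e/8 .$$

{\bf The correction.} For the remaining indices put $\pi_j=e_j/\|h_j\|^2\le\frac12$. Let $\xi_j$ be independent random variables which take each of the values $1,-1$ with probability $\pi_j$, and the value $0$ otherwise. Set
$$g=\sum_j\xi_jh_j,\qquad x'=x-g,\qquad f'=f1_{\Omega_0}+\sum_{j:\,\xi_j=1}\pi_j^{-1}f1_{E_j}.$$
Then $\E g=0$ and $\E f'=f$. By independence and \eqref{pieces},
$$\E\|g\|^2\le2e,\qquad \E\|V'f'-V'f\|^2\le\sum_j\pi_j^{-1}\|V'(f1_{E_j})\|^2\le9c_q^2e .$$
On $E_j$, independence and Jensen's inequality give
$$\E|f'Vx'|=|f|\,\E\bigl|Vx-Vh_j-V(g-\xi_jh_j)\bigr|\le\tfrac15|fVx|+\E|fVg| .$$
On $\Omega_0$ we have $\E|f'Vx'|\le|fVx|+\E|fVg|$. Using \eqref{small}, we obtain
$$\E\|f'Vx'\|_1\le\Bigl(\frac15+\frac18+\frac{\sqrt2}{16}\Bigr)e<\frac e2 .$$
By Markov's inequality, the three required estimates fail with probabilities at most $\frac23$, $\frac18$ and $\frac19$. The sum of these numbers is less than one.
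\end{proof}

\begin{proof}[Proof of Theorem~\ref{holder}]
We may assume that $\dim H=\infty$ and $s>0$. We regard $H$, with an equivalent norm, as a closed subspace of a Banach space $Y$. Then $T=\Phi(z)|_H$, where $\Phi:C^\infty(\C)\to B(Y)$ is a unital homomorphism with $\|\Phi(f)\|\le C\|f\|_{C^s(\Delta)}$.

Suppose first that $H$ is invariant under all $\Phi(f)$. If the support of the distribution $f\mapsto\Phi(f)|_H$ is a single point $\ld$, then $T-\ld$ is nilpotent and $T$ has an eigenvector. Otherwise there are $f,g$ with $fg=0$ such that $\Phi(f)|_H$ and $\Phi(g)|_H$ are non-zero, and the kernel of $\Phi(f)|_H$ is a non-trivial invariant subspace.

We can therefore assume that there is $y\in Y^*$ which vanishes on $H$ and satisfies $y(\Phi(\psi)u)\ne0$ for some $u\in H$ and some smooth $\psi$. Let $\Omega$ be an open disc containing $\Delta$, and let $m$ be the area measure. We may take $\psi\in C_c^\infty(\Omega)$.

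{\bf The operator $V$.} For $\varphi\in C_c^\infty(\Omega)$ consider the Cauchy transform
$$\mathcal C\varphi(z)=\frac1\pi\int\frac{\varphi(w)}{z-w}\,dm(w).$$
Choose $p<\infty$ with $1-2/p>s$, and let $q$ be the conjugate exponent. The transform $\mathcal C$ is bounded from $L^p(\Omega)$ to $C^{1-2/p}(\Delta)$ (see \cite[Chapter I]{vekua}), hence compact from $L^p(\Omega)$ to $C^s(\Delta)$. So the map $\varphi\mapsto(y\circ\Phi(\mathcal C\varphi))|_H$ extends to a compact operator from $L^p(\Omega)$ to $H^*$. Its adjoint is a compact operator $V:H\to L^q(\Omega)$ with
$$\int\varphi\,Vx\,dm=y(\Phi(\mathcal C\varphi)x)\qquad(x\in H,\ \varphi\in C_c^\infty(\Omega)).$$
Since $\psi=\mathcal C(\db\psi)$, we have $Vu\ne0$. The function $z\,\mathcal C\varphi-\mathcal C(z\varphi)$ is constant and $y$ vanishes on $H$. Hence
$$VTx=zVx\qquad(x\in H).$$
From now on we replace $\Omega$ by its subset $\{Vu\ne0\}$.

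{\bf The invariant subspace.} Suppose that $(*)$ fails for some set $G$. Choose a character $\chi$ of $L^\infty(G)$ with $\chi(Vu)\ne0$. Then $\ell=\chi\circ V$ is a non-zero bounded functional with $\ell\circ T=\chi(z)\ell$, and its kernel is a non-trivial invariant subspace.

Suppose now that $(*)$ holds. Choose $f_0\in L^\infty(m)$ with $\|V'f_0\|=1$. Since $V$ is compact, there is a unit vector $x_0$ for which $e_0=\|f_0Vx_0\|_1$ is as small as we wish. Repeated use of Lemma~\ref{step} gives $x_n$ and $f_n$ with
\begin{gather*}
\|f_nVx_n\|_1\le(3/4)^ne_0,\\
\|x_{n+1}-x_n\|+\|V'f_{n+1}-V'f_n\|\le(4+9c_q)(3/4)^{n/2}\sqrt{e_0}.
\end{gather*}
If $e_0$ is small enough, then the limits $x=\lim x_n$ and $\ell=\lim V'f_n$ are non-zero. For every $k\ge0$,
$$\ell(T^kx)=\lim_{n\to\infty}\int z^kf_nVx_n\,dm=0 .$$
So the closed linear span of the orbit of $x$ is a non-trivial invariant subspace.
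\end{proof}

\section{Applications}

In this section $T$, $S$ and $\Phi$ are given by Theorem~\ref{main} for
$$\omega(r)=r+\frac1{\log(2+1/r)}.$$
For this modulus, $[f]\le C_s\|f\|_{C^s(\overline\D)}$ for every $s>1$.

\subsection{The critical smoothness.}
Theorems~\ref{main} and~\ref{holder} give the following statement.

\begin{cor}
For $s<1$, no $C^s$-subscalar Hilbert space operator is transitive. There is a transitive Hilbert space operator which is $C^s$-subscalar for every $s>1$.
\end{cor}

\subsection{Restrictions and quotients.}
The adjoint $S^*$ is generalized scalar, and $T^*$ is a transitive quotient of $S^*$. We obtain the next result.

\begin{cor}
There is a generalized scalar Hilbert space operator with an infinite-dimensional minimal invariant subspace. The thickness of the spectrum cannot be omitted from the theorem of Eschmeier and Prunaru, either for restrictions or for quotients of generalized scalar Hilbert space operators of order two.
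\end{cor}

\subsection{Growth of the resolvent.}
An operator with polynomial growth of the resolvent and with spectrum in the unit circle is generalized scalar, and so it is not transitive (see \cite{colojoara/foias,laursen/neumann}). This fails for general one-dimensional spectra.

\begin{cor}
There is a transitive Hilbert space operator $T$ whose spectrum has Hausdorff dimension at most one and such that, for every $\beta>2$,
$$\|(T-\ld)^{-1}\|\le\frac{C_\beta}{\dist(\ld,\sigma(T))^\beta}\qquad\bigl(0<\dist(\ld,\sigma(T))\le1\bigr).$$
\end{cor}

\begin{proof}
Let $x\in H$, and let $g\in C_c^\infty(\C)$ have support disjoint from $\sigma(T)$. The holomorphic functions $w\mapsto\Phi(g/(w-z))x$, defined off the support of $g$, and $w\mapsto\Phi(g)(w-T)^{-1}x$, defined off $\sigma(T)$, agree on their common domain. Together they form an entire function vanishing at infinity. Hence $\Phi(g)x=0$.

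Fix $\chi\in C_c^\infty(\D)$ equal to one near the origin. For $r=\dist(\ld,\sigma(T))\le1$ put $g=\chi((z-\ld)/r)$ and $f=(1-g)/(z-\ld)$. Then $x=\Phi(f)(T-\ld)x$ for all $x\in H$, and $\|f\|_{C^s(\overline\D)}\le C_sr^{-1-s}$. It remains to take $s=\beta-1$.
\end{proof}

\subsection{The endpoint.}
Among the integer orders, only one is left undecided for Hilbert space operators.

\begin{prob}
Does every subscalar operator of order one on an infinite-dimensional Hilbert space have a non-trivial invariant subspace?
\end{prob}

Neither of our proofs applies to this case. Lemma~\ref{gluing} needs a modulus of continuity for $\nabla f$, while Theorem~\ref{holder} uses the compactness of the Cauchy transform with values in $C^s$.

\end{document}
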